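\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\der}{\mathrm{d}}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\diam}{diam}
\title{Self-similar solutions of a coagulation equation\\ for fractal clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the coagulation equation for Brownian clusters in $\R^3$ which stick at first contact and do not fuse. A particle is described by its volume and by its entire shape, a compact connected set. Diffusion determines both the rate and the outcome of a collision, and no fractal dimension is put into the model. We prove that this equation has a volume-conserving self-similar solution. The size of its clusters grows like $t^{1/D}$, where $D\in(1,3)$ is a nonlinear eigenvalue, and the Hausdorff and Minkowski dimensions of the clusters are equal to $D$. For every initial datum with finite moments, we prove that the mean volume grows linearly in time and that the rescaled distribution of shapes is relatively compact. In each of its limits, the volume is carried by sets of dimension strictly between one and three.
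\end{abstract}

\tableofcontents

\section{Introduction}

Colloidal and aerosol particles that stick together without fusing grow into open, branched aggregates. When the motion is Brownian and every contact is permanent, the process is called diffusion-limited cluster aggregation \cite{Meakin,KBJ}. For dilute systems in three dimensions, simulations and experiments \cite{Weitz,Lin,Friedlander} support three laws:
\begin{itemize}
\item the mean volume of a cluster is proportional to the time $t$;
\item the system is statistically self-similar, with clusters of size $t^{1/D}$;
\item the exponent $D\approx1.8$ is also the fractal dimension of the clusters.
\end{itemize}
The coagulation equations used in applications take $D$ from measurements and insert it into the kernel \cite{Kruis,Vemury}. Here we study an equation in which the geometry is one of the unknowns.

Our starting point is the work of Cristian and Vel\'azquez \cite{CV} on particles described by their volume $v$ and surface area $a$. They construct self-similar profiles when fusion keeps the particles close to spheres. For slow fusion and large initial area they prove that $\langle a\rangle/\langle v\rangle^{2/3}\to\infty$, and they interpret this as the formation of ramified, fractal-like particles. They do not obtain a self-similar description of this second regime. Its geometry cannot be read from $a$ and $v$: a chain and a dense packing of $n$ equal balls have the same area and the same volume.

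We therefore neglect fusion and keep the whole shape. A particle is a pair $\eta=(C,v)$, where $C\subset\R^3$ is compact and connected and $v\ge0$ is the amount of material in it. It diffuses with coefficient $b(C)$. Consider a second particle $\eta'=(C',v')$, rotated by $U\in SO(3)$ and translated by $x$. The two bodies meet exactly when $x$ belongs to
\[
S_U:=C-UC'=\{y-Uy':y\in C,\ y'\in C'\}.
\]
Let $\kappa_U$ be the Newtonian capacity of $S_U$ and $\omega_U$ its equilibrium probability measure. The stationary diffusive flux of $x$ onto $S_U$ is $4\pi(b(C)+b(C'))\kappa_U\omega_U$, see \cite{Spitzer}. We absorb $4\pi$ in the unit of time and average over $U$ with the Haar probability measure. The collision rate is then
\begin{equation}\label{kernel}
K(\eta,\eta'):=\big(b(C)+b(C')\big)\int_{SO(3)}\kappa_U\,\der U,
\end{equation}
and the new particle is
\begin{equation}\label{rule}
\eta''=(C'',v''):=\big(C\cup(UC'+x),\,v+v'\big),
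\end{equation}
where $(U,x)$ has law proportional to $\kappa_U\,\omega_U(\der x)\,\der U$. We write $\E$ for the expectation under this law. The distribution $f_t$ of the particles solves
\begin{equation}\label{eq}
\frac{\der}{\der t}\int\varphi\,\der f_t=\langle\K[f_t],\varphi\rangle,
\end{equation}
where
\[
\langle\K[f],\varphi\rangle:=\frac12\iint K(\eta,\eta')\,\E\big[\varphi(\eta'')-\varphi(\eta)-\varphi(\eta')\big]f(\der\eta)f(\der\eta').
\]
Shapes are identified up to rigid motions. The identity $C'-U^{-1}C=-U^{-1}S_U$ then shows that the law of $\eta''$ is symmetric in $\eta$ and $\eta'$. If $C$ and $C'$ are finite unions of balls, they do not overlap at contact, because $\omega_U$ is carried by $\partial S_U$. In this case $v$ may be taken to be the Lebesgue measure of $C$.

\subsubsection*{Assumptions on the coagulation kernel}

The only freedom in the kernel is the choice of $b$. We assume the Stokes--Einstein law in the following form:
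\begin{equation}\label{mobility}
b>0\text{ is continuous for the Hausdorff distance, and }\ b(\lambda UC+x)=\lambda^{-1}b(C)
\end{equation}
for all $\lambda>0$, $U\in SO(3)$ and $x\in\R^3$. Examples are the inverse of the diameter, of the circumradius or of the mean width. With the circumradius, two balls collide at Smoluchowski's rate $(r+r')(1/r+1/r')$.

Put $\Sigma_{\lambda,\mu}(C,v):=(\lambda C,\mu v)$. If $f_t$ solves \eqref{eq}, then so does
\begin{equation}\label{symmetry}
\theta\,(\Sigma_{\lambda,\mu})_*f_{\theta t},\qquad \theta,\lambda,\mu>0.
\end{equation}
Self-similar solutions that conserve the volume thus have the form
\begin{equation}\label{ansatz}
f_t=\frac1{1+t}\,\big(\Sigma_{(1+t)^\nu,\,1+t}\big)_*g .
\end{equation}
Since $\lambda$ is free in \eqref{symmetry}, dimensional analysis says nothing about $\nu$. It has to be found together with $g$.

\subsubsection*{Physical interpretation of the results}

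We prove that \eqref{eq} has a solution of the form \eqref{ansatz}. For every such solution, $D:=1/\nu$ lies in $(1,3)$, and the volume is carried by sets whose dimension is exactly $D$. The primary particles have disappeared from this solution: its clusters are fractal down to arbitrarily small scales. For general solutions we prove the linear growth of the mean volume, up to constants, and the existence of scaling limits along subsequences. All these limits are fractal.

We do not prove that $g$ or $D$ is unique, that solutions converge to a self-similar one, or that $D$ is close to $1.8$. We take \eqref{eq} as the model of a dilute system and do not derive it from a system of particles.

\subsubsection*{Coagulation of non-spherical clusters in the mathematical literature}

For particles described by their volume alone, self-similar profiles were constructed in \cite{EMR,FL}. Convergence to them was proved for the solvable kernels in \cite{MP} and for perturbations of the constant kernel in \cite{CT}. The model with area and volume is studied in \cite{CV,CV2}. Norris \cite{Norris} developed the Cauchy theory for coagulation on general spaces of types, which is the framework of \eqref{eq}. A lattice version of cluster aggregation is studied in \cite{BPS} in dimension one, where clusters are intervals, and in \cite{BPSS} in higher dimensions. For the related model with a single growing aggregate, the classical result is Kesten's upper bound on the radius \cite{Kesten}. We are not aware of an earlier construction of a self-similar law for cluster aggregation with its true geometry in dimension greater than one.

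As in \cite{EMR,CV}, we obtain the profile as a fixed point in an invariant region. Three difficulties are specific to \eqref{eq}.
\begin{itemize}
\item No conservation law fixes the length scale. We have to extract its growth from the geometry of the collisions.
\item The capacity is discontinuous for the Hausdorff distance, even among connected sets. We show that the average over rotations restores the continuity of the collision operator.
\item Colliding clusters interpenetrate, so the dimension could be smaller than $1/\nu$. We exclude this by a Fourier estimate.
\end{itemize}

\subsection{Notations and plan of the paper}

A \emph{continuum} is a compact connected subset of $\R^3$ with more than one point. Let $\mathcal C$ be the space of continua modulo orientation-preserving rigid motions, with the metric induced by the Hausdorff distance, and let $\mathcal P:=\mathcal C\times[0,\infty)$. Weak convergence of measures is tested with bounded continuous functions. We use the following notation.
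\begin{itemize}
\item $h_C(u):=\max_{y\in C}y\cdot u$, and $\sigma$ is the uniform probability measure on the unit sphere. We measure size by the mean width $w(C):=2\int h_C\,\der\sigma$, which satisfies $\frac12\diam C\le w(C)\le\diam C$. We put $\phi:=w+1/w$.
\item $c(C):=\Cp C$, so that $c\le2w$. Primes refer to the particle: $w'=w(C')$, $c''=c(C'')$, and so on.
\item $M_{k,l}(f):=\int w^kv^l\,\der f$, $M_k:=M_{k,0}$ and $\langle H\rangle:=\int H\,\der f/M_0(f)$.
\item $I_s(\mu,\mu'):=\iint|y-y'|^{-s}\mu(\der y)\mu'(\der y')$ and $I_s(\mu):=I_s(\mu,\mu)$, for $0<s<3$.
\item The symbols $\lesssim$ and $\gtrsim$ hide constants that depend only on $b$ and on the exponents in the formula.
\end{itemize}
The sets $\{\phi\le R,\ v\le R\}\subset\mathcal P$ are compact by Blaschke's selection theorem. Hence \eqref{mobility} gives $1/w\lesssim b\lesssim1/w$.

We recall some potential theory \cite{Landkof,Mattila}. For compact $S$, $1/\Cp S$ is the minimum of $I_1$ over the probability measures on $S$. If $\Cp S>0$, the minimizer $\omega_S$ is unique, and
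\begin{equation}\label{frostman}
\int|x-z|^{-1}\omega_S(\der x)\le1/\Cp S\qquad\text{for all }z\in\R^3.
\end{equation}
The energy $I_s$ is positive definite, and it is lower semicontinuous on probability measures. It equals $\gamma_s\int|\hat\mu|^2|\xi|^{s-3}\der\xi$ for a constant $\gamma_s>0$. The capacity is upper semicontinuous for the Hausdorff distance. The map $S\mapsto\omega_S$ has a Borel graph and is therefore Borel. A set that carries a probability measure with $I_s<\infty$ has Hausdorff dimension at least $s$.

\subsubsection*{Structure of the paper}

Section \ref{s:results} contains the definitions and the main theorems. In Section \ref{s:collision} we analyse a single collision. In Section \ref{s:existence} we find an invariant region and construct the profile. Section \ref{s:dimension} deals with the dimension of the clusters. The appendices contain the proofs of well-posedness and of a known inequality for the capacity.

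\section{Setting and main results}\label{s:results}

We assume \eqref{mobility} throughout.

\begin{defi}
A non-negative measure $f$ on $\mathcal P$ is \emph{admissible} if $M_{0,1}(f)>0$ and $M_{k,l}(f)<\infty$ for all $k\in\R$ and all integers $l\ge0$. A \emph{solution} is a measurable family $(f_t)_{t\ge0}$ of admissible measures whose moments are locally bounded in time, and which satisfies \eqref{eq}, integrated in time, for all bounded Borel $\varphi$.
\end{defi}

A system of equal balls is admissible. Since $K\lesssim\phi\phi'$ by Lemma \ref{l:size}, dominated convergence extends \eqref{eq} to Borel functions bounded by a power of $\phi+v$. In particular, $M_{0,1}$ is conserved.

\begin{prop}\label{p:wp}
Every admissible measure is the initial value of a unique solution. On bounded time intervals, each moment of this solution is bounded in terms of the initial moments.
\end{prop}

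\begin{defi}
An admissible measure $g$ is a \emph{self-similar profile} with exponent $\nu\in\R$ if \eqref{ansatz} is a solution.
\end{defi}

\subsection{Self-similar solutions}

We write $\dim_H$, $\dim_M$ and $\overline{\dim}_M$ for the Hausdorff, Minkowski and upper Minkowski dimensions.

\begin{teo}\label{t:profile}
For every $v_0>0$ there exists a self-similar profile $g$ with $M_{0,1}(g)=v_0$. The exponent of any self-similar profile $g$ satisfies $\frac13<\nu<1$, and
\[
\dim_HC=\dim_MC=D:=1/\nu
\]
for $g$-almost every $(C,v)$ with $v>0$.
\end{teo}

\subsection{Long-time behavior of general solutions}

Given a solution, let $\Pi_t$ be the law of $(C/\langle w\rangle,\,v/\langle v\rangle)$ under $f_t/M_0(f_t)$. It describes a randomly chosen cluster in units of the mean size and the mean volume.

\begin{teo}\label{t:general}
There are constants $A$, $A_{k,l}$ and $1<D_-\le D_+<3$, depending only on $b$, such that every solution has the following properties.
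\begin{enumerate}
\item[(1)] For all large $t$, we have $A^{-1}\le t\,M_0(f_t)\le A$. Thus $\langle v\rangle$ is comparable to $M_{0,1}(f_0)\,t$.
\item[(2)] For each $k\in\R$ and each integer $l\ge0$, we have $M_{k,l}(\Pi_t)\le A_{k,l}$ for all large $t$. The family $(\Pi_t)_{t\ge0}$ is relatively compact.
\item[(3)] Every limit point $\Pi$ of $\Pi_t$ as $t\to\infty$ satisfies $\int c\,\der\Pi\ge A^{-1}$, and
\[
D_-\le\dim_HC\le\overline{\dim}_MC\le D_+
\]
for $\Pi$-almost every $(C,v)$ with $v>0$.
\end{enumerate}
\end{teo}

\begin{rmk}
The capacity is a common approximation of the hydrodynamic radius, but $b=1/c$ does not satisfy \eqref{mobility}. Statement (3) shows that \eqref{mobility} is consistent with this approximation: in the limit, the mean capacity is comparable to the mean diameter.
\end{rmk}

We explain informally where the estimates come from. When two clusters of nearly equal size collide, their union is on average larger than both by a fixed factor. For large $p$, the moment $M_p$ can therefore hardly decrease. Since there are at most of order $1/t$ clusters, the length $\ell=(tM_p)^{1/p}$ grows at least like a power of $t$. On the other hand, a small cluster rarely lands near the convex hull of a large one. Clusters much larger than $\ell$ then grow more slowly than $\ell$, while clusters much smaller than $\ell$ are quickly absorbed. This confines the distribution to the scale $\ell$.

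As for the dimension, a cluster at time $t$ consists of about $t/t'$ clusters of an earlier time $t'$. These are smaller by the factor $(t'/t)^\nu$. The dimension should thus be $1/\nu$, provided that the pieces do not pile up.

\section{Estimates for a single collision}\label{s:collision}

A probability measure is called \emph{$r$-spread} if its orthogonal projection on some line is uniform on an interval of length $r$. A continuum that contains two points at distance $r$ carries such a measure. Indeed, its projection on the line through these points covers the segment between them, and we can lift the uniform measure by a Borel section.

\subsection{The collision rate and the size of the new cluster}

\begin{lem}\label{l:size}
Let $w'\le w$. Then the following statements hold.
\begin{enumerate}
\item[(1)] $\kappa_U\le4w$ and $\int\kappa_U^{-1}\der U\le8(ww')^{-1/2}$. Hence $(w/w')^{1/2}\lesssim K\lesssim w/w'$.
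\item[(2)] $w\le w''\le w+w'$ for all $x\in S_U$, and the second inequality is strict if $\kappa_U>0$.
\item[(3)] $K\,\E[w''-w]\lesssim(ww')^{1/2}$.
\item[(4)] If $w'\ge\frac{39}{40}w$, then $\E[w'']\ge\frac{41}{40}w$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first bound follows from $\diam S_U\le4w$. Take a $w$-spread measure on $C$ and a $w'$-spread measure on $C'$. Let $z$ be the difference of two independent samples of the first, and define $z'$ in the same way from the second. If $y,y'$ are independent samples of the two measures, the law of $y-Uy'$ is carried by $S_U$, and its energy is the mean of $|z-Uz'|^{-1}$. Newton's theorem gives
\[
\int|z-Uz'|^{-1}\der U=\frac1{\max\{|z|,|z'|\}}\le(|z||z'|)^{-1/2}.
\]
The mean of $|z|^{-1/2}$ is at most $w^{-1/2}\int_0^1\!\int_0^1|\alpha-\alpha'|^{-1/2}\der\alpha\,\der\alpha'=\frac83w^{-1/2}$, and likewise for $z'$. This proves the second bound. By Jensen's inequality,
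\begin{equation}\label{meankappa}
\int\kappa_U\,\der U\ge\tfrac18(ww')^{1/2}.
\end{equation}
The bounds for $K$ follow, since $b+b'$ is comparable to $1/w'$.

(2) Place the origin at a common point of $C$ and $UC'+x$. Their support functions $h,h'$ are then non-negative, and
\[
w''=2\int\max\{h,h'\}\,\der\sigma=w+w'-2\int\min\{h,h'\}\,\der\sigma .
\]
If the last integral vanishes, all non-zero $y\in C$ and $y'\in UC'+x$ point in opposite directions. Then $S_U$ lies in a line, and $\kappa_U=0$.

(3) Let $d_u(x):=h_{S_U}(u)-x\cdot u\ge0$ be the depth of $x\in S_U$ in the direction $u$. Since $h_{S_U}(u)=h_C(u)+h_{UC'}(-u)$, we have
\[
h_{C''}(u)-h_C(u)=\big(h_{UC'}(u)+h_{UC'}(-u)-d_u(x)\big)_+\le\big(2w'-d_u(x)\big)_+ .
\]
Two points of depth at most $\delta$ satisfy $|(x-x')\cdot u|\le\delta$. The set of $u$ for which this holds has measure at most $\delta/|x-x'|$. Therefore
\[
\int\omega_U\{d_u\le\delta\}\,\sigma(\der u)\le\Big(\int\omega_U\{d_u\le\delta\}^2\,\sigma(\der u)\Big)^{1/2}\le\big(\delta I_1(\omega_U)\big)^{1/2}=(\delta/\kappa_U)^{1/2}.
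\]
Integration over $0<\delta<2w'$ gives $\int(w''-w)\,\der\omega_U\lesssim w'^{3/2}\kappa_U^{-1/2}$. We multiply by $(b+b')\kappa_U$, use $\kappa_U\le4w$ and integrate in $U$.

(4) Put $x_U:=3\int(h_C-h_{UC'})(u)\,u\,\sigma(\der u)$. Since $\int(x\cdot u)u\,\sigma(\der u)=x/3$,
\[
w''=\frac{w+w'}2+\int\big|h_C(u)-h_{UC'}(u)-x\cdot u\big|\,\sigma(\der u)\ge\frac{w+w'}2+\frac{|x-x_U|}3 .
\]
By \eqref{frostman} and Jensen's inequality, $\int|x-x_U|\,\omega_U(\der x)\ge\kappa_U$. Moreover, $\E[\kappa_U]=\int\kappa_U^2\der U/\int\kappa_U\der U\ge\int\kappa_U\der U\ge w'/8$ by \eqref{meankappa}. Hence $\E[w'']\ge\frac12w+\frac{13}{24}w'$, which implies the claim.
\end{proof}

\begin{cor}\label{c:moments}
There are $K_0,K_1>0$, depending only on $b$, such that every admissible $g$ satisfies
\begin{align}
\langle\K[g],1\rangle&\le-K_0M_0^2,\label{m0}\\
\langle\K[g],w^k\rangle&\lesssim M_{k-1/2}M_{1/2},&&k\ge1,\label{mup}\\
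\langle\K[g],w^p\rangle&\ge-K_1\big(\tfrac{39}{40}\big)^pM_0M_p,&&p\ge30,\label{mlow}\\
\langle\K[g],w^{-k}\rangle&\le-K_0M_{1/2}M_{-k-1/2},&&k>0,\label{mneg}\\
\langle\K[g],v^l\rangle&\lesssim\int v^{l-1}\phi\,\der g\int v\phi\,\der g,&&l=2,3,\dots\label{mvol}
\end{align}
\end{cor}

\begin{proof}
By symmetry it suffices to consider pairs with $w'\le w$. Inequality \eqref{m0} follows from $K\gtrsim1$. Inequality \eqref{mup} follows from $w''^k-w^k\le k(2w)^{k-1}(w''-w)$ and Lemma \ref{l:size}(3).

For \eqref{mlow}, suppose first that $w'\ge\frac{39}{40}w$. Then $\E[w''^p]\ge(\frac{41}{40})^pw^p\ge w^p+w'^p$. Otherwise,
\[
K\,\E[w''^p-w^p-w'^p]\ge-Kw'^p\ge-A\,w^p(w'/w)^{p-1}\ge-A\big(\tfrac{39}{40}\big)^{p-1}w^p,
\]
with $A$ independent of $p$.

For \eqref{mneg}, we use $w''^{-k}-w^{-k}-w'^{-k}\le-w'^{-k}$ and $K\gtrsim(w/w')^{1/2}$, together with $w^{1/2}w'^{-k-1/2}\ge w'^{1/2}w^{-k-1/2}$. Finally, \eqref{mvol} follows from $K\lesssim\phi\phi'$ and $(v+v')^l-v^l-v'^l\lesssim v^{l-1}v'+vv'^{l-1}$.
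\end{proof}

\subsection{Continuity of the collision operator}

Polygonal curves have capacity zero and can approximate a ball in the Hausdorff distance. For a fixed $U$, the capacity $\kappa_U$ is discontinuous for the same reason, as one sees by taking for $C'$ a segment parallel to the teeth of a fine comb. The next lemma shows that such rotations are exceptional.

\begin{lem}\label{l:cont}
Let $C_n\to C$ and $C_n'\to C'$ in the Hausdorff distance, all these sets being continua. Let $\kappa^n_U$ and $\omega_U^n$ correspond to $C_n-UC_n'$. Then, along a subsequence, $\kappa_U^n\to\kappa_U$ and $\omega_U^n\to\omega_U$ weakly for almost every $U$. Consequently, $K\,\E[\varphi(\eta'')]$ is a continuous function of $(\eta,\eta')$ for every continuous $\varphi$.
\end{lem}

\begin{proof}
The functions $\kappa^n$ are uniformly bounded, and $\limsup_n\kappa_U^n\le\kappa_U$ for every $U$. Along a subsequence they have a weak-$*$ limit $\tilde\kappa$ in $L^\infty(SO(3))$. We claim that $\tilde\kappa\ge\kappa$ almost everywhere. Fix a Lebesgue point $U_0$ of $\tilde\kappa$ with $\kappa_{U_0}>0$, and put $\omega:=\omega_{U_0}$.

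\emph{Step 1. Choice of scales.} Let $\alpha_m:=2^m\sum_Q\omega(Q)^2$, where $Q$ runs over the dyadic cubes of side $2^{-m}$. Two points $x,x'$ can lie in the same cube only if $2^m\le\sqrt3/|x-x'|$. Hence $\sum_{m\ge1}\alpha_m\lesssim I_1(\omega)<\infty$, and so
\begin{equation}\label{goodscales}
\liminf_{m\to\infty}m\,\alpha_m=0.
\end{equation}
Fix a large $m$. Put $r:=2^{-m}$ and $B_r:=\{U:\|U-U_0\|\le r\}$.

\emph{Step 2. A trial measure.} For each $Q$ with $\omega(Q)>0$, choose $y_Q\in C$ and $y_Q'\in C'$ with $y_Q-U_0y_Q'\in Q$. For large $n$, the set $C_n$ has a point within distance $r$ of $y_Q$. Consider the intersection of $C_n$ with the closed ball of radius $r$ about this point. Since $C_n$ is a continuum of diameter greater than $2r$, the component of the centre in this intersection reaches the boundary sphere. Thus $C_n$ carries an $r$-spread measure supported within distance $2r$ of $y_Q$. The same holds for $C_n'$ and $y_Q'$.

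Let $\pi_{Q,U}$ be the law of $y-Uy'$, for independent samples $y,y'$ of these two measures. Then $\pi_U:=\sum_Q\omega(Q)\pi_{Q,U}$ is a probability measure on $C_n-UC_n'$. For $U\in B_r$, the support of $\pi_{Q,U}$ lies within distance $Ar$ of $Q$, where $A$ depends only on $C'$.

\emph{Step 3. The energy of one piece.} Define $z,z'$ from the two spread measures as in the proof of Lemma \ref{l:size}(1). Let $U$ be uniform in $B_r$ and independent of them. Put $P(\delta):=\mathbb P(|z-Uz'|\le\delta)$. Conditionally on $U$ and $z'$, this event has probability at most $2\delta/r$. Also $\mathbb P(|z'|\le\rho)\le2\rho/r$. If $|z'|>\rho$, the rotations with $|z-Uz'|\le\delta$ form a set of Haar measure $\lesssim(\delta/\rho)^2$, while $B_r$ has measure $\gtrsim r^3$. Taking $\rho=\delta^{1/3}$, we obtain
\[
P(\delta)\lesssim\frac{\delta\rho}{r^2}+\frac{\delta^2}{\rho^2r^3}\lesssim\frac{\delta^{4/3}}{r^3}.
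\]
We use this for $\delta<r^6$, the bound $2\delta/r$ for $r^6\le\delta\le r$, and the bound $1$ for $\delta>r$. The mean of $I_1(\pi_{Q,U})$ over $B_r$ is then
\[
\int_0^\infty P(\delta)\,\delta^{-2}\der\delta\lesssim r^{-1}\log(1/r)\lesssim m2^m.
\]

\emph{Step 4. The total energy.} Let $\varepsilon>0$. If $\Lambda=\Lambda(A,\varepsilon)$ is large, the pairs of cubes at distance at least $\Lambda r$ contribute at most $(1+\varepsilon)I_1(\omega)$ to $I_1(\pi_U)$. For the other pairs, positive definiteness gives
\[
2\omega(Q)\omega(Q')I_1(\pi_{Q,U},\pi_{Q',U})\le\omega(Q)^2I_1(\pi_{Q,U})+\omega(Q')^2I_1(\pi_{Q',U}).
\]
Each cube occurs in $\lesssim\Lambda^3$ such pairs. Hence, for large $n$, the mean of $1/\kappa_U^n$ over $B_r$ is at most $(1+\varepsilon)/\kappa_{U_0}+A_\varepsilon m\alpha_m$, with $A_\varepsilon$ independent of $m$ and $n$. By Jensen's inequality, the mean of $\tilde\kappa$ over $B_r$ is at least the inverse of this quantity. We let $m\to\infty$ along a sequence given by \eqref{goodscales}, and then $\varepsilon\to0$. This yields $\tilde\kappa(U_0)\ge\kappa_{U_0}$ and proves the claim.

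\emph{Step 5. Conclusion.} The claim and the bound $\limsup_n\kappa^n\le\kappa$ imply that $\kappa^n\to\kappa$ in $L^1$. Along a further subsequence the convergence holds almost everywhere, and $\kappa_U>0$ almost everywhere by Lemma \ref{l:size}(1). For such $U$, every weak limit point of $\omega_U^n$ is carried by $S_U$ and has energy at most $1/\kappa_U$. It is therefore $\omega_U$. The last assertion follows by dominated convergence, since the union in \eqref{rule} depends continuously on $C$, $C'$ and $x$.
\end{proof}

\section{Existence of self-similar solutions}\label{s:existence}

\subsection{An invariant region}

Put $A_0:=\max\{1,1/K_0\}$, and fix an integer $p\ge30$ with
\begin{equation}\label{choicep}
K_1\big(\tfrac{39}{40}\big)^pA_0\le\tfrac12 .
\end{equation}
We call an admissible measure $g$ \emph{normalized} if $M_0(g)\le A_0$ and $M_p(g)=M_{0,1}(g)=1$. By \eqref{symmetry}, every solution can be rescaled so that its initial value is normalized.

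Let $f$ be the solution with normalized initial value $g$. For $\tau=\log(1+t)$, define
\begin{equation}\label{flow}
\ell(\tau):=\big(e^\tau M_p(f_t)\big)^{1/p},\qquad g_\tau=T_\tau g:=e^\tau\big(\Sigma_{1/\ell(\tau),\,e^{-\tau}}\big)_*f_t .
\end{equation}
Then $M_p(g_\tau)=M_{0,1}(g_\tau)=1$. Let $\beta:=\der\log\ell/\der\tau$. If $\varphi\circ\Sigma_{\lambda,\mu}=\lambda^k\mu^l\varphi$, equation \eqref{eq} becomes
\begin{equation}\label{rescaled}
\frac{\der}{\der\tau}\int\varphi\,\der g_\tau=(1-l-k\beta)\int\varphi\,\der g_\tau+\langle\K[g_\tau],\varphi\rangle .
\end{equation}
By \eqref{m0}, $\dot M_0\le M_0-K_0M_0^2$, so $g_\tau$ stays normalized. Uniqueness and \eqref{symmetry} show that $(T_\tau)$ is a semigroup.

The choice $\varphi=w^p$ in \eqref{rescaled} gives $p\beta=1+\langle\K[g_\tau],w^p\rangle$. We have $M_k\le A_0+1$ for $0\le k\le p$. Thus \eqref{mup}, \eqref{mlow} and \eqref{choicep} imply
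\begin{equation}\label{beta}
\frac1{2p}\le\beta\lesssim1 .
\end{equation}

\begin{prop}\label{p:region}
There are constants $A_k,B_l\ge1$, depending only on $b$, such that the set $\X$ of normalized measures with
\begin{equation}\label{region}
M_k\le A_k\quad(k\in\mathbb Z,\ k<0\text{ or }k\ge4p),\qquad M_{0,l}\le B_l\quad(l=2,3,\dots)
\end{equation}
satisfies $T_\tau\X\subset\X$. For any normalized $g$, each inequality in \eqref{region} holds for $T_\tau g$ when $\tau$ is large. Moreover, the whole orbit of $g$ lies in an invariant set of the same form with larger constants.
\end{prop}

\begin{proof}
For $k\ge4p$, \eqref{beta} gives $1-k\beta\le-1$. By \eqref{mup} and H\"older's inequality, there is $L_k>0$ with
\begin{equation}\label{ode1}
\dot M_k\le-M_k+L_kM_k^{1-1/(2k)} .
\end{equation}
We choose $A_k$ larger than the positive zero of the right-hand side.

Once $M_{4p}\le A_{4p}$, interpolation of $M_p=1$ with $M_{4p}$ gives
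\begin{equation}\label{lower}
M_0,\ M_{1/2},\ M_1\gtrsim1 .
\end{equation}
For $k>0$, H\"older's inequality and $M_0\le A_0$ give $M_{-k-1/2}\gtrsim M_{-k}^{1+1/(2k)}$. Hence \eqref{mneg}, \eqref{beta} and \eqref{lower} imply, for some $L_{-k}>0$,
\begin{equation}\label{ode2}
\dot M_{-k}\le L_{-k}M_{-k}-L_{-k}^{-1}M_{-k}^{1+1/(2k)} .
\end{equation}
We choose $A_{-k}$ in the same way.

Once the required moments of $\phi$ are bounded, we have
\[
\int v\phi\,\der g_\tau\le M_{0,1}^{1/2}M_{0,2}^{1/4}\Big(\int\phi^4\,\der g_\tau\Big)^{1/4}\lesssim M_{0,2}^{1/4},\qquad\int v^{l-1}\phi\,\der g_\tau\lesssim M_{0,l}^{1-1/l}.
\]
By \eqref{mvol}, the first bound gives the case $l=2$ of
\begin{equation}\label{ode3}
\dot M_{0,l}\le-M_{0,l}+L_l'M_{0,l}^{1-1/l}.
\end{equation}
This determines $B_2$. When $M_{0,2}\le B_2$, the two bounds give \eqref{ode3} for $l\ge3$, which determines $B_l$.

Each of \eqref{ode1}, \eqref{ode2} and \eqref{ode3} uses only finitely many bounds obtained before it. By comparison, each bound in \eqref{region} is therefore preserved and is reached in finite time. At every step the constant may be increased at will, which proves the last assertion.
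\end{proof}

The set $\X$ is convex. It contains the unit mass at a ball with $w=v=1$. It is weakly compact by Prokhorov's theorem, and all moments are continuous on it by uniform integrability. By Lemma \ref{l:cont}, so is $g\mapsto\langle\K[g],\varphi\rangle$ for every continuous $\varphi$ bounded by a power of $\phi+v$. The same holds for the larger sets in Proposition \ref{p:region}.

\begin{proof}[Proof of Theorem \ref{t:general}, statements (1) and (2)]
We may assume that $f_0$ is normalized. Then $M_0(f_t)=M_0(g_\tau)/(1+t)$, and (1) follows from $M_0(g_\tau)\le A_0$ and \eqref{lower}. Furthermore,
\begin{equation}\label{Pi}
\Pi_t=M_0^{-1}\big(\Sigma_{M_0/M_1,\,M_0}\big)_*g_\tau,
\end{equation}
where the moments are those of $g_\tau$. Thus (2) follows from Proposition \ref{p:region}, \eqref{lower} and H\"older's inequality.
\end{proof}

\subsection{The fixed point}

\begin{lem}\label{l:semigroup}
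Each $T_\tau$ is weakly continuous on $\X$ and on the larger sets in Proposition \ref{p:region}. Each orbit is weakly continuous in $\tau$.
\end{lem}

\begin{proof}
Let $g^n\to g$ in such a set, and let $f^n$ be the corresponding solutions. On bounded time intervals their moments are bounded uniformly in $n$. Hence they take values in a weakly compact set and are uniformly Lipschitz in total variation. Along a subsequence, $f_t^n$ converges weakly to some $f_t$ for all $t$.

By Lemma \ref{l:cont} and the moment bounds, we can pass to the limit in \eqref{eq} for bounded continuous $\varphi$. The resulting identity between measures also holds for bounded Borel $\varphi$. By uniqueness, $f$ is the solution with initial value $g$, and the whole sequence converges. The moments $M_p(f_t^n)$ converge as well, so $T_\tau g^n\to T_\tau g$. Continuity in $\tau$ follows from the Lipschitz bound and the continuity of $\ell$.
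\end{proof}

\begin{proof}[Proof of Theorem \ref{t:profile}. Existence]
By the Schauder--Tychonoff theorem, $T_{2^{-n}}$ has a fixed point in $\X$. The sets of these fixed points are compact and decrease with $n$, so they have a common element $g$. By continuity in $\tau$, we have $T_\tau g=g$ for all $\tau$. Then $\beta$ is equal to the constant $\nu:=(1+\langle\K[g],w^p\rangle)/p$, and $\ell=e^{\nu\tau}$. Thus \eqref{flow} is exactly \eqref{ansatz}. A dilation of $v$ gives $M_{0,1}=v_0$.
\end{proof}

To study profiles and scaling limits together, we introduce the attractor
\[
\A:=\bigcap_{\tau\ge0}T_\tau\X .
\]

\begin{lem}\label{l:attractor}
We have $T_\tau\A=\A$ for all $\tau$. The set $\A$ contains all limit points as $\tau\to\infty$ of orbits of normalized measures. It also contains all self-similar profiles with $M_p=M_{0,1}=1$.
\end{lem}

\begin{proof}
The inclusion $T_\tau\A\subset\A$ is clear. For $g\in\A$, the sets $T_\tau^{-1}(g)\cap T_{\tau'}\X$ are non-empty and compact, and they decrease with $\tau'$. This gives the opposite inclusion.

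Let $g_{\tau_n}\to g$ with $\tau_n\to\infty$, and fix $\tau$. By Proposition \ref{p:region}, a subsequence of $g_{\tau_n-\tau}$ converges to an element of $\X$. Its image under $T_\tau$ is $g$, so $g\in\A$.

For a profile, \eqref{ansatz} and \eqref{m0} give $M_0=-\langle\K[g],1\rangle\ge K_0M_0^2$. If $M_p=M_{0,1}=1$, the profile is therefore normalized. It is then a fixed point of the semigroup, with $\ell=e^{\nu\tau}$, and hence a limit point of its own orbit.
\end{proof}

\section{The dimension of the clusters}\label{s:dimension}

\subsection{Colliding clusters overlap little}

Let $\mathcal E_{s,\varepsilon}(C)$ be the minimum of $I_s$ over the probability measures on the closed $\varepsilon$-neighbourhood of $C$. This is a lower semicontinuous function of $C$, and $\mathcal E_{s,\varepsilon}\lesssim\varepsilon^{-s}$. By compactness and lower semicontinuity of $I_s$, it increases to $\mathcal E_{s,0}$ as $\varepsilon\downarrow0$. Note that $\mathcal E_{1,0}=1/c$. The function
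\[
\Psi_{s,\varepsilon}(\eta):=v^2\,\mathcal E_{s,\varepsilon}(C)
\]
is the least energy with which the volume $v$ can be distributed near $C$. We show that collisions increase it only slightly. The use of spherical averages follows Mattila's treatment of intersections of rotated sets \cite{Mattila}, and the bound \eqref{sjolin} below is due to Sj\"olin \cite{Sjolin}.

\begin{lem}\label{l:overlap}
For $0<s<3$ and $\delta>0$ there is $A_{s,\delta}$ such that
\[
\langle\K[g],\Psi_{s,\varepsilon}\rangle\le\delta\int\Psi_{s,\varepsilon}\,\der g+A_{s,\delta}
\qquad\text{for all }g\in\X\text{ and }0<\varepsilon\le1 .
\]
\end{lem}

\begin{proof}
Write $\Psi=\Psi_{s,\varepsilon}$, and let $\mu,\mu'$ be minimizers for $C,C'$. Let $\mu'_{U,x}$ be the image of $\mu'$ under $y\mapsto Uy+x$. Using $v\mu+v'\mu'_{U,x}$ as a trial measure, we get
\begin{equation}\label{cross}
\Psi(\eta'')-\Psi(\eta)-\Psi(\eta')\le2vv'I_s(\mu,\mu'_{U,x}).
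\end{equation}
The function $|z|^{-s}$ is a positive superposition of Gaussians. Applying Fourier inversion to each of them and then Tonelli's theorem, we obtain
\begin{equation}\label{fourier}
\int I_s(\mu,\mu'_{U,x})\,\omega_U(\der x)\le\gamma_s\int|\xi|^{s-3}\,|\hat\mu(\xi)|\,|\hat\mu'(U^{-1}\xi)|\,|\hat\omega_U(\xi)|\,\der\xi .
\end{equation}
Let $\rho\ge1$. The region $|\xi|\le\rho$ contributes $\lesssim\rho^s$.

For the other region we need the bound
\begin{equation}\label{sjolin}
R^{s-1}\int|\hat\mu'(Ru)|^2\sigma(\der u)\lesssim(1+w')^2I_s(\mu'),\qquad R\ge1 .
\end{equation}
To prove it, place the origin in $C'$. We apply $|G(R)|^2\le2\int_R^{R+1}(|G|^2+|G'|^2)$ to $G(R)=\hat\mu'(Ru)$ and integrate in $u$. The left-hand side of \eqref{sjolin} is then $\lesssim\int|\xi|^{s-3}(|\hat\mu'|^2+|\nabla\hat\mu'|^2)\der\xi$. Up to constants, this integral is $I_s(\mu')+\sum_jI_s(y_j\mu')$. Since $|y|\le1+2w'$ on the support of $\mu'$, \eqref{sjolin} follows.

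Now multiply \eqref{fourier} by $(b+b')\kappa_U$ and integrate in $U$. On $|\xi|>\rho$ we apply the Cauchy--Schwarz inequality in $(U,\xi)$, with $\kappa_U|\hat\omega_U(\xi)|/|\xi|$ as the first factor. By \eqref{sjolin}, the square of the second factor has integral
\[
\int_{|\xi|>\rho}|\xi|^{s-3}|\hat\mu(\xi)|^2\,|\xi|^{s-1}\int|\hat\mu'(U^{-1}\xi)|^2\der U\,\der\xi\lesssim(1+w')^2I_s(\mu)I_s(\mu').
\]
Therefore
\begin{equation}\label{crossbound}
K\,\E[I_s(\mu,\mu'_{U,x})]\lesssim\rho^sK+\Gamma_\rho\big(I_s(\mu)I_s(\mu')\big)^{1/2},
\end{equation}
where
\[
\Gamma_\rho^2:=(b+b')^2(1+w')^2\int\kappa_U^2\int_{|\xi|>\rho}\frac{|\hat\omega_U(\xi)|^2}{|\xi|^2}\,\der\xi\,\der U .
\]
The double integral equals
\[
\frac1{\gamma_1}\int\kappa_U\,\der U-\int\kappa_U^2\int_{|\xi|\le\rho}\frac{|\hat\omega_U(\xi)|^2}{|\xi|^2}\,\der\xi\,\der U .
\]
It is $\lesssim w+w'$, it decreases to $0$ as $\rho\to\infty$, and it is continuous in $(C,C')$ by Lemma \ref{l:cont}. By Dini's theorem, $\Gamma_\rho\to0$ uniformly on compact sets. The moment bounds in $\X$ then give
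\[
\sup_{g\in\X}\|\Gamma_\rho\|_{L^2(g\otimes g)}\to0\qquad\text{as }\rho\to\infty .
\]
Finally, \eqref{cross}, \eqref{crossbound} and the Cauchy--Schwarz inequality in $g\otimes g$ yield
\[
\langle\K[g],\Psi\rangle\lesssim\rho^s\Big(\int v\phi\,\der g\Big)^2+\|\Gamma_\rho\|_{L^2(g\otimes g)}\int\Psi\,\der g .
\]
It remains to choose $\rho$ large.
\end{proof}

Let $\mathcal N_\varepsilon(C)$ be the least number of closed balls of radius $\varepsilon$ that cover $C$.

\begin{lem}\label{l:scales}
Let $g_0\in\X$, and let $g_\tau$ and $\ell$ be given by \eqref{flow}.
\begin{enumerate}
\item[(1)] We have $\int\mathcal N_{1/\ell(\tau)}\,\der g_\tau\lesssim e^\tau$.
\item[(2)] Let $0<s<3$ and $s\bar\nu<1$. Suppose that $\ell(\tau)\le Ae^{\bar\nu(\tau-\tau')}\ell(\tau')$ whenever $0\le\tau'\le\tau$. Then $\int\Psi_{s,1/\ell(\tau)}\,\der g_\tau$ is bounded by a constant that depends only on $b$, $s$, $\bar\nu$ and $A$.
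\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\mathcal N_1(C'')\le\mathcal N_1(C)+\mathcal N_1(C')$ and $\mathcal N_1\lesssim(1+w)^3$. Hence
\[
e^{-\tau}\int\mathcal N_{1/\ell(\tau)}\,\der g_\tau=\int\mathcal N_1\,\der f_t\le\int\mathcal N_1\,\der g_0\lesssim1 .
\]
(2) Put $y(\tau):=\int\Psi_{s,1/\ell(\tau)}\der g_\tau=e^{-\tau}\ell(\tau)^s\int\Psi_{s,1}\der f_t$. Then $y(0)\lesssim1$. Since $\ell\ge1$, Lemma \ref{l:overlap} with $\delta:=(1-s\bar\nu)/2$ gives
\[
\dot y=(s\beta-1)y+\langle\K[g_\tau],\Psi_{s,1/\ell(\tau)}\rangle\le(s\beta-1+\delta)y+A_{s,\delta}.
\]
The integrating factor from $\tau'$ to $\tau$ is $(\ell(\tau)/\ell(\tau'))^se^{-(1-\delta)(\tau-\tau')}\le A^se^{-\delta(\tau-\tau')}$. Gr\"onwall's inequality concludes the proof.
\end{proof}

\subsection{Growth of the capacity}

To exclude $D=3$ we use the Brunn--Minkowski inequality for the capacity: for non-empty compact sets $E_0,E_1\subset\R^3$,
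\begin{equation}\label{BM}
\Cp(E_0+E_1)\ge\Cp E_0+\Cp E_1 .
\end{equation}
It is due to Borell \cite{Borell} for convex bodies and to Akman \cite[Theorem A]{Akman} in general. Since the general case is very recent, we give a proof in Appendix \ref{a:BM}.

\begin{lem}\label{l:cap}
We have $\E[c''^3]\ge c^3+c'^3$. If $0<c'\le c$, then $\E[c''^3]\ge c^3+c'^3+c'^6/(3c^3)$.
\end{lem}

\begin{proof}
If one of the capacities vanishes, the claim follows from monotonicity. Let $0<c'\le c$, $\mu=\omega_C$ and $\mu'=\omega_{C'}$. By \eqref{frostman} and \eqref{BM},
\[
\int I_1(\mu,\mu'_{U,x})\,\omega_U(\der x)\le\frac1{\kappa_U}\le\frac1{c+c'} .
\]
We use the trial measure $\lambda\mu+(1-\lambda)\mu'_{U,x}$ on $C''$, with $\lambda=c^2/(c^2+c'^2)$. With $q:=c'/c\le1$, this gives
\[
\E\Big[\frac1{c''}\Big]\le\frac{\lambda^2}c+\frac{(1-\lambda)^2}{c'}+\frac{2\lambda(1-\lambda)}{c+c'}=\frac1c\Big(1+\frac{q^3}{1+q+q^2}\Big)^{-1}\le\frac1{c\,(1+q^3/3)} .
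\]
By Jensen's inequality, $\E[c''^3]\ge c^3(1+q^3/3)^3\ge c^3(1+q^3+q^6/3)$.
\end{proof}

\subsection{Proof of the dimension estimates}

\begin{proof}[Proof of Theorem \ref{t:general}, statement (3)]
By \eqref{Pi} and Lemma \ref{l:attractor}, it suffices to prove the assertions for $g\in\A$ in place of $\Pi$.

\emph{Step 1. An upper bound for the growth of $\ell$.} By Lemma \ref{l:size}(2), the continuous function $g\mapsto\langle\K[g],w\rangle/M_1(g)$ is negative on the compact set $\X$. It is therefore at most $\nu_+-1$, for some $\nu_+\in(\frac12,1)$. Along orbits in $\X$, \eqref{rescaled} gives $\frac{\der}{\der\tau}\log M_1\le\nu_+-\beta$. Since $M_1$ is bounded above and below on $\X$,
\begin{equation}\label{ellup}
\ell(\tau)\lesssim e^{\nu_+(\tau-\tau')}\ell(\tau'),\qquad0\le\tau'\le\tau .
\end{equation}

\emph{Step 2. The lower bound for the dimension.} Let $s<D_-:=1/\nu_+$. For any $\tau$, we can write $g=T_\tau g_0$ with $g_0\in\X$, and then $\ell(\tau)\ge e^{\tau/(2p)}$ by \eqref{beta}. We apply Lemma \ref{l:scales}(2) and let $\tau\to\infty$. Monotone convergence gives
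\begin{equation}\label{energy}
\int v^2\mathcal E_{s,0}\,\der g\lesssim1 .
\end{equation}
Hence $\dim_HC\ge D_-$ for almost every $(C,v)$ with $v>0$.

\emph{Step 3. A lower bound for the growth of $\ell$.} Since $D_->1$, we may take $s=1$ in \eqref{energy}. By the Cauchy--Schwarz inequality,
\[
1=\Big(\int v\,\der g\Big)^2\le\int\frac{v^2}c\,\der g\int c\,\der g\lesssim\int c\,\der g .
\]
This is the claimed bound for the capacity. As $c\le2w$, it follows that $\int c^3\der g$ is bounded above and below on $\A$. It also follows that $g\{\delta\le c\le1/\delta\}\gtrsim1$ for some $\delta>0$ depending only on $b$. Lemma \ref{l:cap} and $K\gtrsim1$ now give $\langle\K[g],c^3\rangle\gtrsim1$ on $\A$. By \eqref{rescaled}, there is $\nu_->\frac13$ such that $\frac{\der}{\der\tau}\log\int c^3\der g_\tau\ge3\nu_--3\beta$ along orbits in $\A$. Along these orbits we conclude that
\begin{equation}\label{elllow}
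\ell(\tau)\gtrsim e^{\nu_-\tau}.
\end{equation}

\emph{Step 4. The upper bound for the dimension.} By Lemma \ref{l:attractor}, we can write $g=T_\tau g_0$ with $g_0\in\A$. Lemma \ref{l:scales}(1) and \eqref{elllow} give $\int\mathcal N_\varepsilon\,\der g\lesssim\varepsilon^{-D_+}$ for $\varepsilon\le1$, where $D_+:=1/\nu_-<3$. For $s>D_+$, the sum $\sum_m2^{-ms}\mathcal N_{2^{-m}}$ is therefore finite $g$-almost everywhere. Hence $\overline{\dim}_MC\le D_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:profile}. Dimension]
After dilating $C$ and $v$, we may assume that $M_p=M_{0,1}=1$. By Lemma \ref{l:attractor}, $g$ belongs to $\A$, and its orbit is constant with $\ell=e^{\nu\tau}$. Thus \eqref{ellup} and \eqref{elllow} give $\frac13<\nu_-\le\nu\le\nu_+<1$.

Step 2 above now applies with $\nu$ in place of $\nu_+$, and Step 4 applies with $\nu$ in place of $\nu_-$. We obtain $1/\nu\le\dim_HC\le\overline{\dim}_MC\le1/\nu$ for almost every $(C,v)$ with $v>0$. The lower Minkowski dimension lies between these two dimensions, so the proof is complete.
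\end{proof}

\appendix

\section{Well-posedness of the time-dependent problem}\label{a:wp}

\begin{proof}[Proof of Proposition \ref{p:wp}]
We follow the method of \cite{Norris}. Replace $K$ by $K_n:=K\mathbf 1_{\{K\le n\}}$. The weight $1+v+\phi$ is subadditive in collisions. The truncated operator is thus a bounded quadratic map on the measures with norm $\int(1+v+\phi)^m\der|f|$, for each $m$. Picard iteration, with the loss term treated by an integrating factor, gives a non-negative local solution $f^n$.

The moments $M_k$ with $k\le1$ do not increase, and $M_{0,1}$ is constant. The upper bounds \eqref{mup} and \eqref{mvol} also hold for $K_n$. They give, first for $k>1$ and then for $l\ge2$,
\[
\dot M_k\lesssim(M_0+M_k)M_{1/2},\qquad\dot M_{0,l}\lesssim M_{0,l}\int\phi^l\,\der f^n .
\]
Hence $f^n$ is global, and its moments are bounded on each interval $[0,T]$, uniformly in $n$.

Let $n<n'$, $h:=f^n-f^{n'}$, $F:=f^n+f^{n'}$ and $\|h\|:=\int\phi\,\der|h|$. By symmetry of the collision rule,
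\[
\partial_th=-\lambda h+G,\qquad\lambda(\eta):=\frac12\int K_n(\eta,\eta')F(\der\eta'),
\]
where
\[
G=\frac12\iint K_n\,\E[\delta_{\eta''}-\delta_{\eta'}]\,h(\der\eta)F(\der\eta')+G_0 .
\]
The remainder $G_0$ comes from the pairs with $K>n$. The moment bounds give $\|G_0\|\le A_T/n$. Duhamel's formula yields
\[
\|h_t\|+\int_0^t\!\int\lambda\phi\,\der|h|\,\der t'\le\int_0^t\|G\|\,\der t' .
\]
Since $\phi''\le\phi+\phi'$ and $K\lesssim\phi\phi'$, we have, after increasing $A_T$,
\[
\|G\|\le\int\lambda\phi\,\der|h|+\iint K\phi'\,|h|(\der\eta)F(\der\eta')+\frac{A_T}n\le\int\lambda\phi\,\der|h|+A_T\|h\|+\frac{A_T}n .
\]
The terms with $\lambda$ cancel, and Gr\"onwall's inequality shows that $(f^n)$ is a Cauchy sequence. Its limit is a solution with the stated bounds. The same computation for two solutions, with $K$ in place of $K_n$ and $G_0=0$, proves uniqueness.
\end{proof}

\section{The Brunn--Minkowski inequality for the capacity}\label{a:BM}

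We prove \eqref{BM} by comparing level sets, as is done for convex bodies in \cite{Borell,CS}. By approximation from outside, we may assume that $E_0$ and $E_1$ are finite unions of closed balls.

Let $u_0,u_1,u$ be the probabilities that Brownian motion hits $E_0$, $E_1$ and $E_0+E_1$, as functions of the starting point. Each is continuous, equals $1$ on its set and is harmonic outside it. Its product with $|x|$ tends to the capacity of the set at infinity. We claim that
\begin{equation}\label{levels}
u(x_0+x_1)\ge\min\{u_0(x_0),u_1(x_1)\}\qquad\text{for all }x_0,x_1\in\R^3 .
\end{equation}
Taking $x_i=(\Cp E_i)z$ and letting $|z|\to\infty$ then gives \eqref{BM}.

Inequality \eqref{levels} is trivial if $x_0+x_1\in E_0+E_1$. It follows from monotonicity if $x_0\in E_0$ or $x_1\in E_1$. Suppose that it fails somewhere, and put $V:=u+\delta(1+|x|^2)^{-1/2}$ with $\delta>0$ small. Define
\[
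F_i(x_0,x_1):=u_i(x_i)-V(x_0+x_1),\qquad i=0,1.
\]
Then $\min\{F_0,F_1\}$ attains a positive maximum. Near the point where it is attained, the three functions are smooth, with $\Delta u_i=0$ and $\Delta V<0$. Let $p_0,p_1,p$ be the gradients of $u_0,u_1,V$ at that point, and let $Q_0,Q_1,Q$ be their Hessian forms.

If $F_0<F_1$ at the maximum, then $F_0$ has a local maximum in $x_0$, although it is strictly subharmonic in $x_0$. The case $F_1<F_0$ is symmetric. Hence $F_0=F_1$ there. No direction increases both functions to first order, so some convex combination $F=\lambda F_0+(1-\lambda)F_1$ has zero gradient. This means that $\lambda p_0=p=(1-\lambda)p_1$.

If $(p_0,p_1)\ne(0,0)$, then $\{F_0=F_1\}$ is locally a smooth hypersurface, and $F$ has a local maximum on it. Its tangent space contains $(\lambda h,(1-\lambda)h)$ for every $h\in\R^3$. Therefore $\lambda^3Q_0+(1-\lambda)^3Q_1\le Q$. Taking traces contradicts $\Delta V<0$.

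If $p_0=p_1=0$, then $p=0$. Taylor expansion in the direction $(h,h)$ gives $\min\{Q_0(h),Q_1(h)\}\le4Q(h)$. The form $Q_0-Q_1$ has trace zero, so it vanishes on each vector of some orthonormal basis. Summing over this basis gives $0\le4\Delta V$, which is again a contradiction. This proves \eqref{levels}.

\end{document}
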